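\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand\bbC{\mathbb C}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\cV{\mathcal V}
\newcommand\cW{\mathcal W}
\newcommand\cX{\mathcal X}
\newcommand\cZ{\mathcal Z}
\newcommand\CI{{\mathcal C}^{\infty}}
\newcommand\pa{\partial}
\newcommand\dbar{\bar{\partial}}
\newcommand\bZ{\overline{Z}}
\newcommand\hX{\widehat{X}}
\newcommand\hF{\widehat{F}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rind}{R-Ind}

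\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Kuranishi Spaces, Stable Embeddings and\\
Stein Fillings for 3-Dimensional CR-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the local structure of the set of embeddable CR-structures on a
compact, 3-dimensional, contact manifold. Near each of its points, after a
holomorphic change of coordinates in the Fr\'echet space of all deformations,
this set is the product of a finite dimensional complex analytic set and a
closed linear subspace. The linear factor accounts for the motions of the
boundary within a complex surface. No stability hypothesis is needed, and the
filling may have arbitrary normal singularities. As applications we show that
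every embeddable structure has an embedding that is stable under all
embeddable deformations, and that a compact set of embeddable structures has
only finitely many minimal fillings, up to diffeomorphism.
\end{abstract}

\section*{Introduction}

Let $Y$ be a compact, connected 3-manifold with a contact structure
$H=\ker\theta.$ A strictly pseudoconvex CR-structure supported by $H$ is
\emph{embeddable} if its smooth CR-functions embed $Y$ into some $\bbC^N.$ In
this dimension most perturbations of an embeddable structure are not
embeddable. Since the work of Burns and Epstein~\cite{BE}, a basic problem has
been to describe the set of those that are. Epstein introduced the relative
index for this purpose in~\cite{Ep1}. Continuing~\cite{EH}, he bounded it
in~\cite{Ep2} for small deformations of CR-manifolds with a suitable
pseudoconcave cap, and then, in~\cite{Ep3}, he bounded it from above in
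general. This shows that the set of embeddable structures is closed in the
$\CI$-topology. In this paper we determine the local structure of this closed
set.

We fix an embeddable reference structure $T^{0,1}_bY,$ and let $\dbar f,$
$\pa f$ denote the restrictions of $df$ to $T^{0,1}_bY,$ $T^{1,0}_bY.$ The
deformations of the reference structure are the elements $\phi$ of the
Fr\'echet space
\begin{equation}
\cD=\CI(Y;\Hom(T^{0,1}_bY,T^{1,0}_bY))
\end{equation}
with $|\phi|<1.$ If $Z$ is a local unitary frame for $T^{1,0}_bY,$ then $\phi$
is represented by a function, and the deformed structure is spanned by
$\bZ+\phi Z.$ Its CR-functions form the null-space of
$\dbar_\phi=\dbar+\phi\pa.$ We let $\cE\subset\cD$ denote the set of embeddable
deformations. A map between open subsets of Fr\'echet spaces is
\emph{holomorphic} if it is continuous, and holomorphic on complex lines.
Replacing the reference structure by $\phi_1\in\cE$ amounts to the holomorphic
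change of coordinates $\phi\mapsto(\phi-\phi_1)/(1-\bar\phi_1\phi).$

Each $\phi\in\cE$ is the boundary of a unique compact, normal Stein space
$\hX_\phi,$ see~\cite{HL}. We call its minimal resolution, $X_\phi,$ the
\emph{minimal filling}. If $\cS_\phi$ is the Szeg\H o projector of $\phi,$ then
the \emph{relative index} $\Rind(\cS_0,\cS_\phi)$ is the Fredholm index of
$\cS_\phi:\range\cS_0\to\range\cS_\phi.$

For a complex valued function $u,$ let $\xi_u$ be the complex contact vector
field with $\theta(\xi_u)=u.$ We define $D_\phi u\in\cD$ by
\begin{equation}
[\xi_u,\bZ+\phi Z]\equiv (D_\phi u)Z\pmod{\bZ+\phi Z},
\label{defD}
\end{equation}
and we set $\cW=D_0\,\CI(Y;\bbC).$ The tensors $D_\phi u$ are the infinitesimal
deformations obtained by moving a hypersurface within a fixed complex surface,
see~\cite{BlE,Ch,CE}.

\begin{definition}
A holomorphic curve $t\mapsto\phi(t)\in\cD$ is a \emph{wiggle} if
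$\dot\phi=D_\phi u$ for a holomorphic family of functions $u(t)\in\CI(Y;\bbC).$
\end{definition}

\begin{definition}
A smooth CR-function $f$ is \emph{stable} if, for every sequence $\phi_n\to0$
in $\cE,$ there are functions $f_n\to f$ in $\CI(Y)$ with
$\dbar_{\phi_n}f_n=0.$ An embedding is stable if its components are.
\end{definition}

The subspace $\cW$ has infinite dimension and infinite codimension, and there
is no integrability condition to cut down its complement. Our main result says
that embeddability does so.

\begin{theorem}\label{thm1}
Let $(Y,T^{0,1}_bY)$ be a compact, connected, embeddable, strictly
pseudoconvex, 3-dimensional CR-manifold. There are a splitting
$\cD=\bbC^d\oplus\cW\oplus\cN'$ into closed subspaces, with $d<\infty,$ a
complex analytic subset $K$ of a neighborhood of $0\in\bbC^d,$ and a
biholomorphic map $\Psi$ between neighborhoods of $0$ in $\cD,$ with
$\Psi(0)=0,$ such that:
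\begin{enumerate}
\item $\Psi(z,w,n)$ is embeddable if and only if $z\in K$ and $n=0.$
\item For small $(z,w)\in K\times\cW,$ the curve $t\mapsto\Psi(z,tw,0)$ is a
wiggle. If $\phi=\Psi(z,w,0),$ then $\Rind(\cS_0,\cS_\phi),$ the singularities
of $\hX_\phi,$ and the diffeomorphism type of $X_\phi$ depend only on $z.$
\end{enumerate}
The range of $\Psi$ contains every $\phi\in\cD$ of sufficiently small
$H^4$-norm.
\end{theorem}

We call $K$ the \emph{Kuranishi space}. As any point of $\cE$ can serve as the
reference structure, we obtain:

\begin{corollary}\label{cor1}
The set $\cE$ is locally contractible. It is locally a finite union of locally
closed, complex Fr\'echet submanifolds, on each of which the relative index is
constant. Any two points in a connected component of $\cE$ are joined by a
finite chain of holomorphic discs in $\cE.$
\end{corollary}

For the standard sphere $K$ is a point, and the structure of $\cE$ is known from
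the work of Burns and Epstein, Bland, Lempert, and Curry and
Ebenfelt~\cite{BE,Bl,Le3,CE}. We show in Corollary~\ref{cor3} that $K$ is a
point for every strictly pseudoconvex hypersurface in $\bbC^2.$ This proves, in
the Fr\'echet category, Conjecture~1.3 of Cheng~\cite{Ch}. For general $Y$ the
closest earlier results are the formal theory of Bland and Epstein~\cite{BlE},
the slice theorem of Bland and Duchamp~\cite{BD} for the action of the contact
group, and Miyajima's construction~\cite{Mi} of a Kuranishi family for the
\emph{stably} embeddable deformations of the link of a singularity.

Catlin and Lempert~\cite{CL} showed that embeddings can be unstable, so the
stable theory does not describe all of $\cE.$ We show that instability can
always be removed by a single, better choice of embedding.

\begin{theorem}\label{thm2}
For $Y$ as in Theorem~\ref{thm1}, the stable CR-functions form a subalgebra of
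finite codimension in the algebra of smooth CR-functions, and $Y$ has a stable
embedding.
\end{theorem}

Our last result concerns the topology of the fillings.

\begin{theorem}\label{thm3}
As $\phi$ varies over a compact subset of $\cE,$ or over a small neighborhood of
a point in $\cE,$ the minimal fillings $X_\phi$ fall into finitely many
diffeomorphism types.
\end{theorem}

In~\cite{Ep3} it is shown that the first Betti number, signature and Euler
characteristic of $X_\phi$ take finitely many values for small $\phi.$ Some
restriction on $\phi$ is needed, as a contact 3-manifold can have infinitely
many Stein fillings, see~\cite{OS,BV}.

The proof of Theorem~\ref{thm1} has three parts. A small deformation $\phi$ is
embeddable precisely when a certain operator $E_\phi,$ of Hankel type, has
finite rank. We first show that its singular vectors cannot concentrate at
points of $Y.$ For this we use Takeuchi's positivity theorem~\cite{Ta}, and the
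fact that CR-functions form an algebra. Next we deduce that an embeddable
deformation is determined by its component in $\cW$ and finitely many further
parameters. Finally we integrate the wiggles. The evolution equation loses
derivatives, but it induces an equation of Lax type for $E_\phi.$ Hence its
formal solutions preserve the rank, and for embeddable initial data the second
step forces them to converge.

\section{The Heisenberg calculus and regular maps}

We write $\|\cdot\|_m$ for the norm of the Sobolev space $H^m,$ and $\Gamma^k$
for the Folland--Stein space of sections with $k$ horizontal derivatives in
$L^2.$ The spaces $H^3,H^4$ and $\Gamma^3$ are algebras of continuous functions,
$H^4\subset\cC^2,$ and the inclusion $\Gamma^1\subset L^2$ is compact. The volume
form $\theta\wedge d\theta$ defines a bilinear pairing $\langle\cdot,\cdot\rangle$
between sections of dual bundles, and $B^t$ denotes the transpose of $B.$

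We use the following facts about the Heisenberg calculus $\Psi^*_H,$
see~\cite{BG,Po}. It is a filtered, asymptotically complete algebra, closed
under adjoints and transposes, with a multiplicative principal symbol. The
symbols of functions, and that of $[Z,\bZ]\in\Psi^2_H,$ are central. Operators
of order $k$ map $\Gamma^{j+k}$ to $\Gamma^j.$ Those of order $0$ are bounded,
and those of order $-1$ are compact, on each $H^m$ and each $\Gamma^j.$ If
$\Delta_b$ is the sub-Laplacian, then $Q=(\Id+\Delta_b)^{-1/2}\in\Psi^{-1}_H.$ If
$N\in\Psi^{-1}_H,$ then $\Id+N$ has a parametrix. Hence the Riesz projector,
$\pi_N,$ of $N$ at $-1$ is a finite rank smoothing operator, and
\begin{equation}
\Id+N+\pi_N\text{ has an inverse in }\Psi^0_H.
\label{riesz}
\end{equation}

A structure is embeddable if and only if its $\dbar$-operator has closed range
in $L^2,$ see~\cite{Bu,Ko}. Let $\cS=\cS_0$ and $\Pi$ be the orthogonal
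projectors onto $\ker\dbar$ and $\ker\dbar^*,$ and let $G$ be the partial inverse
of $\dbar.$ By~\cite[\S25]{BG}, $\cS,\Pi\in\Psi^0_H$ and $G\in\Psi^{-1}_H.$ They
satisfy
\begin{equation}
G\dbar=\Id-\cS,\quad \dbar G=\Id-\Pi,\quad \cS G=0,\quad \Pi\dbar=0.
\label{hodge}
\end{equation}
By~\cite{HL,Le2}, $Y$ bounds a strictly pseudoconvex domain in a complex
surface. Each $y\in Y$ therefore has a \emph{peak function}: a smooth
CR-function equal to $1$ at $y$ and of modulus less than $1$ elsewhere,
see~\cite[IX.C]{GuR}.

To obtain $\CI$-results on a fixed Sobolev neighborhood we use a version of
Angenent's parameter trick~\cite{An}. Every real contact vector field is a
difference of Reeb fields, so we can choose Reeb fields $T_1,\dots,T_l$ that span
$TY$ at each point. We fix connections on all bundles. Let $U_s$ denote any one
of the groups generated by the $\nabla_{T_i};$ it acts trivially on finite
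dimensional parameters.

\begin{definition}
Fix $m\geq3.$ A holomorphic map $F$ between open subsets of finite products of
spaces $H^m$ and $\bbC^k$ is \emph{regular} if, for each of these groups,
$F_s(x)=U_sF(U_{-s}x)$ is a $\CI$-function of $(s,x)$ near every point
$(0,x_0),$ with $x_0$ in the domain of $F.$
\end{definition}

\begin{lemma}\label{lem1}
Operators in $\Psi^0_H,$ pointwise products, and holomorphic maps from open
subsets of $\bbC^k$ to finite dimensional spaces of smooth sections are regular.
So are compositions of regular maps, and inverses of regular biholomorphic
maps. A regular map carries smooth sections to smooth sections, and is
holomorphic in the $\CI$-topology.
\end{lemma}
\begin{proof}
In suitable Darboux coordinates $T_i$ is a coordinate vector field commuting
with the standard Heisenberg frame. Commutation with it differentiates the full
symbol in a base variable, so $[\nabla_{T_i},\Psi^0_H]\subset\Psi^0_H.$ All
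iterated commutators of $B\in\Psi^0_H$ with $\nabla_{T_i}$ are thus bounded on
$H^m,$ and $U_sBU_{-s}$ is smooth in the operator norm. The claims about products,
finite dimensional families and compositions are clear. For inverses, apply the
inverse function theorem to $F_s,$ with $s$ as a parameter; the local inverse is
$U_sF^{-1}U_{-s}.$

If $x$ is smooth, then $U_sF(x)=F_s(U_sx)$ is a smooth curve in $H^m.$
Differentiating at $s=0$ shows that $\nabla_{T_i}^kF(x)\in H^m$ for all $k,$ and
that it depends continuously on $x\in\CI.$ As $\sum_i\nabla_{T_i}^{2k}$ is
elliptic, $F$ is continuous in the $\CI$-topology. Cauchy's formula shows that
it is holomorphic in this topology as well.
\end{proof}

\section{The obstruction operator}

In what follows $\|\phi\|_4<\epsilon,$ where $\epsilon>0$ is decreased finitely
many times, and $\cE_\epsilon=\{\phi\in\cE:\|\phi\|_4<\epsilon\}.$ Let $A$ be the
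algebra of smooth CR-functions; it is dense in $A^k=\cS\Gamma^k.$ Let $\Omega$ be
the space of smooth sections in $\ker\dbar^t=\range\Pi^t.$ It is an $A$-module,
and its $L^2$-closure, $\Omega^0,$ is dual to $\Pi L^2.$

We reduce the equation $\dbar_\phi v=0$ in the spirit of~\cite{BE,Ep1}. Set
$B=\pa G\in\Psi^0_H.$ The operator $\Id+\phi B$ and its transpose are invertible
on $L^2,$ $\Gamma^2$ and $H^4.$ We define
\begin{equation}
\begin{split}
&L_\phi=\Id-G(\Id+\phi B)^{-1}\phi\pa=(\Id+G\phi\pa)^{-1},\\
&\Pi_\phi=\Pi(\Id+\phi B)^{-1},\qquad E_\phi=\Pi_\phi\,\phi\pa\,\cS.
\end{split}
\end{equation}
By Lemma~\ref{lem1}, for smooth $\phi$ these operators preserve smooth sections,
and they depend holomorphically on $\phi.$ We regard $E_\phi$ as an operator on
CR-functions, and $E^t_\phi$ as an operator on $\Omega^0.$ For $f\in A^1$ and
$v\in\Gamma^1$ we have
\begin{equation}
\dbar_\phi L_\phi f=E_\phi f,\qquad \cS L_\phi f=f,\qquad
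\Pi_\phi\dbar_\phi v=E_\phi\cS v.
\label{schur}
\end{equation}
The first two identities follow from~\eqref{hodge}, and the third from
\begin{equation}
\dbar_\phi v=(\Id+\phi B)\dbar v+\phi\pa\cS v.
\label{split}
\end{equation}
If $\dbar_\phi v=0,$ then applying $G$ gives $v=L_\phi\cS v.$ Thus $\cS$ maps
$\ker\dbar_\phi$ isomorphically onto $\ker E_\phi,$ with inverse $L_\phi.$ We set
$r(\phi)=\rank E_\phi.$ For $\phi\in\cE_\epsilon$ it follows that
$r(\phi)=\Rind(\cS_0,\cS_\phi).$

The rank criterion and bound in the next proposition are due to
Epstein~\cite{Ep1,Ep3}. We need the additional estimate, which comes from the
Bochner formula of Chanillo, Chiu and Yang~\cite{CCY} and Takeuchi's
theorem~\cite[Theorem 1.1]{Ta}: \emph{the CR Paneitz operator of a compact,
embeddable, strictly pseudoconvex 3-manifold is non-negative.}

\begin{proposition}\label{prop1}
There are constants $C,M$ such that, for $\phi\in\cD$ with
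$\|\phi\|_4<\epsilon,$ the conditions $\phi\in\cE,$ $r(\phi)<\infty$ and
$r(\phi)\leq M$ are equivalent. When they hold,
\begin{equation}
\|g\|_{\Gamma^1}\leq C\|g\|_0\quad\text{for all }g\in\range E_\phi.
\label{rangeest}
\end{equation}
\end{proposition}
\begin{proof}
By~\eqref{split}, $\dbar_\phi\Gamma^1=(\Id+\phi B)(\ker\Pi\oplus E_\phi A^1).$ If
$r(\phi)<\infty,$ this space is closed in $L^2.$ By Friedrichs' lemma it is then
the range of the maximal operator, so $\phi$ is embeddable.

Now let $\phi\in\cE_\epsilon.$ We use the Tanaka--Webster connection of
$(\phi,\theta)$ in a unitary frame, with torsion $A_{11}$ and curvature $W.$ The
Paneitz operator is $v\mapsto(P_{\bar1}v)_{,1},$ where
$P_{\bar1}v=v_{1\bar1\bar1}-iA_{\bar1\bar1}v_1.$ With $\mu=v_{\bar1},$ the
commutation relations in~\cite{Lee} give
\begin{equation}
P_{\bar1}v=\mu_{,1\bar1}+i\mu_{,0}=2\mu_{,1\bar1}-\mu_{,\bar11}+W\mu.
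\end{equation}
The Paneitz operator is real and symmetric, so Takeuchi's theorem applies to
complex valued $v.$ After integrating by parts it reads
\begin{equation}
\|\mu_{,\bar1}\|_0^2\leq2\|\mu_{,1}\|_0^2-\int_YW|\mu|^2\,\theta\wedge d\theta.
\label{bochner}
\end{equation}
Take $v=L_\phi f,$ with $f\in A,$ and let $g=E_\phi f=\dbar_\phi v.$ Locally
$\mu=(1-|\phi|^2)^{-1/2}g,$ and $Zg=O(|g|)$ because $\dbar^*g=0.$ Therefore
\begin{equation}
(1-|\phi|^2)\mu_{,\bar1}=\bZ g+O(|g|),\qquad
(1-|\phi|^2)\mu_{,1}=\bar\phi\,\bZ g+O(|g|).
\end{equation}
The implied constants and $W$ are controlled by the $\cC^2$-norm of $\phi.$ For
small $\epsilon,$ \eqref{bochner} gives~\eqref{rangeest} on $E_\phi A.$ The
compactness of $\Gamma^1\subset L^2$ now bounds $\dim E_\phi A$ uniformly, and
$E_\phi A^1=E_\phi A$ by density.
\end{proof}

Next we compute how $E_\phi$ changes along a wiggle. If $T$ is the Reeb field
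of $\theta,$ then $\xi_u=uT+i(\bZ u)Z-i(Zu)\bZ.$ We write
$[\xi_u,\bZ]=a_1\bZ+a_2Z$ and $[\xi_u,Z]=a_3Z+a_4\bZ.$ Each $a_j$ is a differential
operator of Heisenberg order $2$ applied to $u,$ and the principal part of $a_2$
is $-i\bZ^2u.$ By~\eqref{defD},
\begin{equation}
D_\phi u=a_2+\xi_u\phi+(a_3-a_1)\phi-a_4\phi^2.
\label{Dformula}
\end{equation}
The expression $\cL=\xi_u-a_1-a_4\phi$ defines a global operator on
$(0,1)$-forms, and~\eqref{defD} is equivalent to
\begin{equation}
(D_\phi u)\pa=\cL\dbar_\phi-\dbar_\phi\xi_u.
\label{lax0}
\end{equation}

\begin{proposition}\label{prop2}
For smooth $\phi$ and $u,$ the derivative of $E_\phi$ in the direction $D_\phi u$
is given on $A$ by
\begin{equation}
dE_\phi[D_\phi u]=\mathsf aE_\phi-E_\phi\mathsf b,\quad\text{where }
\mathsf a=\Pi_\phi\cL,\quad\mathsf b=\cS\xi_uL_\phi.
\label{lax}
\end{equation}
\end{proposition}
\begin{proof}
Differentiating the definition gives $dE_\phi[\psi]=\Pi_\phi\psi\pa L_\phi.$ Now
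use~\eqref{lax0} and~\eqref{schur}.
\end{proof}

\section{Compactness for small embeddable deformations}

A set of sections is \emph{base point free} if it has no common zero on $Y.$ In
this section $E_\phi$ acts from $A^3$ to $\Pi L^2,$ and $(\cdot,\cdot)$ is the
inner product of $\Gamma^3.$

\begin{proposition}\label{prop3}
Let $\phi_n\in\cE$ tend to $0$ in $H^4.$ After passing to a subsequence,
$r(\phi_n)=r$ is constant and there are singular value decompositions
\begin{equation}
E_{\phi_n}f=\sum_{j=1}^rs_{jn}(f,e_{jn})g_{jn},\qquad
0<s_{1n}\leq\cdots\leq s_{rn},
\end{equation}
in which the orthonormal sets $\{e_{jn}\}\subset A^3$ and
$\{g_{jn}\}\subset\Pi L^2$ converge in norm, to $\{e_j\}$ and $\{g_j\}.$
Moreover there is a base point free ideal $J\subset A$ such that
\begin{equation}
(a,e_j)=0\text{ and }\Pi(ag_j)=0,\quad\text{for all }a\in J,\ 1\leq j\leq r.
\end{equation}
\end{proposition}
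\begin{proof}
We write $E_n,L_n,\Pi_n,\dbar_n$ for the operators defined by $\phi_n.$ In the
operator norm, $L_n\to\Id$ on $\Gamma^3$ and $\Pi_n\to\Pi$ on $L^2.$ By
Proposition~\ref{prop1} we can assume that $r$ is constant, that $g_{jn}\to g_j$
in norm, and that $e_{jn}\to e_j$ weakly. Let $\cG$ be the span of the $g_j,$ and
set
\begin{equation}
A'=\{a\in A:(a,e_j)=0\text{ for }1\leq j\leq r\}.
\label{limitspace}
\end{equation}
Each $a\in A'$ is the $\Gamma^3$-limit of a sequence $a_n\in\ker E_n.$

\emph{Step 1: an ideal annihilating $\cG.$} Multiplication by $a\in A$ preserves
$\ker\Pi=\range\dbar.$ Hence $a\cdot g=\Pi(ag)$ makes $\Pi L^2$ into an
$A$-module. Let $a\in A',$ with $a_n$ as above, and write $g_{jn}=\dbar_nv_n,$
with $v_n\in\Gamma^3.$ As $\dbar_nL_na_n=0,$ equation~\eqref{schur} gives
\begin{equation}
\Pi_n\big((L_na_n)g_{jn}\big)=\Pi_n\dbar_n\big((L_na_n)v_n\big)\in\range E_n.
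\end{equation}
In the limit we obtain $A'\cdot\cG\subset\cG.$ Since $A'$ has finite codimension,
the submodule $A\cdot\cG$ is finite dimensional. Let $I\subset A$ be its
annihilator. If $p$ is a peak function at $y,$ then $\Pi(p^kg)\to0$ for every
$g\in L^2.$ The eigenvalues of $p$ on $A\cdot\cG$ therefore have modulus less
than $1.$ If $\chi$ is its characteristic polynomial, then $\chi(p)\in I,$ and its
value at $y$ is $\chi(1)\neq0.$ Thus $I$ is base point free.

\emph{Step 2: products.} We say that a bounded sequence $f_n\in A^3$ has
\emph{level} $k$ if $(f_n,e_{jn})\to0$ for all $j>k.$ This is a linear condition,
which is unaffected by adding a sequence tending to $0$ in norm. Every bounded
sequence has level $r.$ For $k\geq1$ we have two evident facts:
\begin{enumerate}
\item[(i)] A sequence of level $k$ satisfies $\|E_nf_n\|_0=O(s_{kn}),$ after
adding a sequence tending to $0$ in norm.
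\item[(ii)] If $\|E_nf_n\|_0=o(s_{kn}),$ then $f_n$ has level $k-1.$
\end{enumerate}
Given bounded sequences $f_n,f_n'$ in $A^3,$ let
$q_n=\cS\big((L_nf_n)(L_nf'_n)\big).$ Then $q_n-f_nf'_n\to0$ in $\Gamma^3,$ and
by~\eqref{schur} and the Leibniz rule
\begin{equation}
E_nq_n=\Pi_n\big((L_nf_n)E_nf_n'\big)+\Pi_n\big((L_nf'_n)E_nf_n\big).
\label{leibniz}
\end{equation}
If $f_n\to a\in I,$ then $\Pi_n((L_nf_n)g_{jn})\to\Pi(ag_j)=0$ for each $j.$ In
this case the first term on the right is $o(\|E_nf'_n\|_0).$ The same remark
applies to the second term.

Suppose that $a,a'\in I$ have level $k\geq1,$ as constant sequences. It follows
from (i), \eqref{leibniz} and (ii) that $aa'$ has level $k-1.$ By induction the
elements of the ideal $I^{2^j}$ have level $r-j,$ for $0\leq j\leq r.$ The base
point free ideal $J=I^{2^r}$ is therefore contained in $A'\cap I.$

\emph{Step 3: norm convergence.} We show that every weakly null sequence
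$f_n\in A^3$ has level $0.$ Assume that all such sequences have level $k\geq1.$
Choose finitely many $a_i\in J$ without common zero, and set
$b_i=\bar a_i/\sum_l|a_l|^2.$ The sequences $v_{in}=\cS(b_if_n)$ are weakly null.
As $[\cS,b_i]$ is compact,
\begin{equation}
\sum_ia_iv_{in}-f_n=\sum_ia_i[\cS,b_i]f_n\longrightarrow0\quad\text{in }\Gamma^3.
\end{equation}
Apply~\eqref{leibniz} to a sequence in $\ker E_n$ converging to $a_i,$ and to the
modification of $v_{in}$ given by (i). The second term vanishes and the first is
$o(s_{kn}).$ Hence each $a_iv_{in},$ and therefore $f_n,$ has level $k-1.$ This
proves the claim. For $f_n=e_{jn}-e_j$ it gives $(e_{jn}-e_j,e_{jn})\to0.$ Thus
$e_j$ is a unit vector, and the convergence is in norm.
\end{proof}

\begin{definition}
A pair of subspaces $U\subset A,$ $U'\subset\Omega$ is \emph{generating} if
$\pa U$ and $U'$ are base point free.
\end{definition}

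The pair $(A,\Omega)$ is generating. Indeed, as $Y$ is embeddable, the
differentials of CR-functions span the annihilator of $T^{0,1}_bY$ at each point.
Moreover $h\mapsto h\rfloor(\theta\wedge d\theta)$ identifies $\Omega$ with the
closed 2-forms annihilated by $T^{0,1}_bY,$ and these include $df\wedge df'$ for
$f,f'\in A.$ If $J$ is a base point free ideal, then $(J,J\Omega)$ is also
generating, because $a\pa f=\pa(af)-f\pa a.$

For finite dimensional $V\subset A$ and $V'\subset\Omega,$ let $\Gr_r$ be the
manifold of pairs of subspaces $U\subset V,$ $U'\subset V',$ both of codimension
$r.$ We set
\begin{equation}
\gamma(\phi)=(V\cap\ker E_\phi,\ V'\cap\ker E^t_\phi).
\end{equation}

\begin{proposition}\label{prop4}
There are finite dimensional spaces $V,V',$ a constant $C,$ and compact sets
$\cC_r\subset\Gr_r$ of generating pairs, such that for small $\epsilon$ and all
$\phi\in\cE_\epsilon:$
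\begin{enumerate}
\item[(a)] Each $f\in A^3$ is congruent modulo $\ker E_\phi$ to an element of $V$
of norm at most $C\|f\|_{\Gamma^3}.$ Each $h\in\Omega^0$ is congruent modulo
$\ker E^t_\phi$ to an element of $V'$ of norm at most $C\|h\|_0.$
\item[(b)] $\gamma(\phi)\in\cC_{r(\phi)}.$
\end{enumerate}
\end{proposition}
\begin{proof}
Choose increasing sequences $V_m,V'_m$ of finite dimensional spaces, whose
unions are $\CI$-dense in $A,\Omega.$ We say that $\phi$ is $m$-good if (a) holds
for $V_m,V'_m$ with $C=m,$ and the pair $(U,U')=\gamma(\phi),$ formed with
$V_m,V_m',$ satisfies: for each $y\in Y$ there are $f\in U,$ $h\in U'$ with
\begin{equation}
\|f\|_{\Gamma^3},\ \|h\|_0\leq m\quad\text{and}\quad|\pa f(y)|,\ |h(y)|\geq1.
\end{equation}
The last condition defines a compact set of generating pairs, and $m$-good
implies $(m+1)$-good. If the proposition fails, then there are
$\phi_n\in\cE_{1/n}$ that are not $n$-good. Pass to a subsequence as in
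Proposition~\ref{prop3}.

For large $m$ the functionals $(\cdot,e_j)$ are independent on $V_m,$ and the
$\langle g_j,\cdot\rangle$ are independent on $V'_m.$ The unions over $m$ of their
common null-spaces in $V_m,V'_m$ are then $\CI$-dense in their common null-spaces
in $A,\Omega.$ The latter contain $J$ and $J\Omega.$ Hence, for some large $m,$ the
null-spaces in $V_m,V'_m$ form a generating pair. By the norm convergence of
$e_{jn}$ and $g_{jn},$ this pair is the limit of $\gamma(\phi_n),$ and (a) holds
for large $n$ with a fixed constant. A tail of the subsequence is thus $m'$-good
for a fixed $m',$ which is a contradiction.
\end{proof}

\begin{remark}\label{rem1}
By (a), the bilinear form $\langle E_\phi f,h\rangle$ on $V\times V'$ has rank
$r(\phi),$ and $\gamma(\phi)$ consists of its left and right null-spaces.
Property (a) persists if $V$ is enlarged.
\end{remark}

\section{Reduction to finitely many parameters}

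Let $\gamma=(U,U')$ be a finite dimensional generating pair, with bases
$\{f_i\},\{h_j\}.$ The conditions $U\subset\ker E_\phi$ and
$U'\subset\ker E^t_\phi$ are equivalent to the vanishing of
\begin{equation}
\cF(\phi,\gamma)=\Big(\Pi(\Id+\phi B)^{-1}\phi\pa f_i,\
Q\cS^t\pa^t\phi^t(\Id+B^t\phi^t)^{-1}h_j\Big)_{i,j}.
\end{equation}
As $Q\cS^t\pa^t\in\Psi^0_H,$ this is a regular map on $H^4.$ It is regular jointly
in $(\phi,\gamma)$ if we use local holomorphic frames over $\Gr_r.$ Its
derivative at $\phi=0$ is
\begin{equation}
\Lambda\psi=\big(\Pi\psi\pa f_i,\ Q\cS^t\pa^t\psi^th_j\big)_{i,j},\qquad
\Lambda\in\Psi^0_H.
\end{equation}
Since $E_0=0,$ Proposition~\ref{prop2} shows that $\Lambda D_0=0.$ We use both
functions and 2-forms so that the following lemma holds with no loss of
derivatives.

\begin{lemma}\label{lem2}
There are $R_1\in\Psi^{-2}_H,$ $C_1\in\Psi^0_H$ and $N\in\Psi^{-1}_H$ such that
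\begin{equation}
D_0R_1+C_1\Lambda=\Id+N.
\label{parametrix}
\end{equation}
\end{lemma}
\begin{proof}
By a partition of unity it suffices to work locally, with trivialized bundles.
Let $\equiv$ denote equality of principal symbols. From~\eqref{hodge} and
$\dbar^*\Pi=0$ we have $\bZ G\equiv\Id-\Pi,$ $\Pi\bZ\equiv0$ and $Z\Pi\equiv0.$ The
symbol of $c=[Z,\bZ]$ is central, so
\begin{equation}
\Pi Z\equiv\Pi Z\bZ G\equiv c\,\Pi G,\qquad
\Delta_b\Pi\equiv-(Z\bZ+\bZ Z)\Pi\equiv-c\,\Pi.
\end{equation}
Hence $\Pi G\equiv-Q^2\Pi Z,$ and
\begin{equation}
\Id\equiv\Pi+\bZ(\Pi+\bZ G)G\equiv\Pi-\bZ Q^2\Pi Z+\bZ^2G^2.
\label{symbolid}
\end{equation}
Transposing the first identity in~\eqref{hodge} gives $-\bZ G^t\equiv\Id-\cS^t,$
so $\Pi\cS^t\equiv\Pi.$ Locally some $Zf_i$ and some $h_j$ do not vanish. The
corresponding components of $\Lambda$ are $\Lambda_i\equiv(Zf_i)\Pi$ and
$\Lambda'_j\equiv-h_jQ\cS^tZ.$ Thus
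\begin{equation}
\Pi\equiv(Zf_i)^{-1}\Lambda_i,\qquad
\Pi Z\equiv-h_j^{-1}\Pi Q^{-1}\Lambda'_j,\qquad \bZ^2\equiv iD_0.
\end{equation}
Substituting these in~\eqref{symbolid} proves the lemma.
\end{proof}

Homotopy operators like the next one appear in~\cite{Mi,BD}. We include the
short proof.

\begin{proposition}
There is an $R\in\Psi^{-2}_H$ such that $P=D_0R$ is a projector of $\cD$ onto
$\cW.$
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem2} to one generating pair. On the $L^2$-closure
$\overline\cW$ we have $\Id+N=D_0R_1,$ so $N$ preserves $\overline\cW.$ The
resolvent of a compact operator preserves its closed invariant subspaces.
Hence $\pi_N$ and $B_1=(\Id+N+\pi_N)^{-1}$ preserve $\overline\cW.$ For $w\in\cW$
we obtain $w=D_0R_1B_1w+\pi_NB_1w,$ and the last term lies in the finite
dimensional space $\cW\cap\range\pi_N.$ Choose a finite rank smoothing operator
$R_2$ with $D_0R_2=\Id$ on this space, and set $R=(R_1+R_2\pi_N)B_1.$
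\end{proof}

We fix $R,$ and set $\cN=\ker P\subset\cD.$ Given $\gamma_0\in\cC_r,$ take $C_1,N$
from Lemma~\ref{lem2} for this pair, and let $\pi=\pi_{(\Id-P)N}.$ For $\gamma$
near $\gamma_0$ define
\begin{equation}
\Theta(\phi,\gamma)=P\phi+(\Id-P)C_1\cF(\phi,\gamma)+\pi\phi.
\end{equation}
Then $\Theta(0,\gamma)=0.$ By~\eqref{parametrix} the derivative in $\phi$ at
$(0,\gamma_0)$ is $\Id+(\Id-P)N+\pi,$ which is invertible by~\eqref{riesz}. So
there is a neighborhood $O$ of $\gamma_0$ such that the maps
$\Theta(\cdot,\gamma),$ for $\gamma\in O,$ have local inverses $\Xi(\cdot,\gamma)$
on a fixed $H^4$-ball. The map $\Xi$ is regular and Lipschitz. For small
$\epsilon$ and $\gamma\in O,$
\begin{equation}
\cF(\phi,\gamma)=0\quad\text{implies}\quad\phi=\Xi(P\phi+\pi\phi,\gamma).
\label{reduction}
\end{equation}
This follows from the identity $\phi=\Xi(\Theta(\phi,\gamma),\gamma).$ It
therefore also holds for formal power series $(\phi(t),\gamma(t))$ with constant
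term in $\{\|\phi\|_4<\epsilon\}\times O.$

We cover $\cC_0,\dots,\cC_M$ by finitely many such \emph{charts} $O,$ and choose
$\epsilon$ small for all of them. Applying~\eqref{reduction} with
$\gamma=\gamma(\phi)$ gives:

\begin{corollary}\label{cor2}
For $\phi\in\cE_\epsilon$ we have
\begin{equation}
\|\phi\|_4\leq C(\|P\phi\|_4+\|\phi\|_0).
\label{apriori}
\end{equation}
If $\phi_n\in\cE_{\epsilon/2}$ and $P\phi_n$ converges in $\cD,$ then a
subsequence of $\phi_n$ converges in $\cD$ to an element of $\cE_\epsilon.$
\end{corollary}
\begin{proof}
The estimate holds because $\Xi(0,\gamma)=0$ and $\pi$ is smoothing. For the
second claim, pass to a subsequence on which $\gamma(\phi_n)$ converges in one
chart and $\pi\phi_n$ converges in $\range\pi,$ and apply Lemma~\ref{lem1} to
$\Xi.$ The limit has rank at most $M,$ so it is embeddable.
\end{proof}

\section{Integrating the wiggles}

By~\eqref{Dformula}, $(D_\phi-D_0)R$ is a sum of operators in $\Psi^0_H,$
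multiplied by $\phi,$ $\phi^2$ or $\nabla\phi.$ Its norm on $H^3$ is therefore
$O(\|\phi\|_4).$ For $\phi\in\cD$ with $\|\phi\|_4<\epsilon,$ and $w\in\cW,$ we set
\begin{equation}
u(\phi,w)=R\big(\Id+P(D_\phi-D_0)R\big)^{-1}w,\qquad\cV(\phi,w)=D_\phi u(\phi,w).
\end{equation}
These are regular functions of $(\phi,\nabla\phi,w)$ in $H^3,$ so they are
holomorphic in the $\CI$-topology. They are linear in $w,$ and
\begin{equation}
P\cV(\phi,w)=w,\qquad\|\cV(\phi,w)\|_3\leq C\|w\|_3.
\label{Vprops}
\end{equation}
We consider the initial value problem
\begin{equation}
\dot\phi=\cV(\phi,w),\qquad\phi(0)=\phi_0.
\label{flow}
\end{equation}
Curves of this kind, starting at the standard sphere, were constructed by Curry
and Ebenfelt~\cite{CE} by other methods. The equation loses a derivative, so
existence theory in Banach spaces does not apply. It does have a unique formal
solution, $\sum c_k(\phi_0,w)t^k.$ The coefficient $c_k$ is a holomorphic function
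of $(\phi_0,w)$ with values in $\cD,$ homogeneous of degree $k$ in $w.$

\begin{proposition}\label{prop6}
There is a $\delta>0$ such that, if $\phi_0\in\cE_\delta$ and $\|w\|_4<\delta,$
then the formal solution converges in $\cD$ for $|t|<2.$ Its sum lies in
$\cE_{\epsilon/2},$ and satisfies
\begin{equation}
r(\phi(t))=r(\phi_0),\quad P\phi(t)=P\phi_0+tw,\quad
\|\phi(t)\|_4\leq C(\|\phi_0\|_4+\|w\|_4).
\label{flowprops}
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: convergence for small $t.$} Here we allow any
$\phi_0\in\cE_\epsilon$ and $w\in\cW.$ Let $r=r(\phi_0),$ let $\hat\phi(t)$ be the
formal solution, and set $E(t)=E_{\hat\phi(t)}.$ By~\eqref{lax},
$\dot E=\mathsf aE-E\mathsf b,$ where $\mathsf a,\mathsf b$ are formal series of
operators on smooth sections. Solve $\dot{\mathsf A}=\mathsf{aA}$ and
$\dot{\mathsf B}=-\mathsf{Bb}$ formally, with initial value $\Id.$ Then
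$E(t)=\mathsf A(t)E(0)\mathsf B(t).$ Hence all $(r+1)\times(r+1)$ minors of the
form $\langle E(t)f,h\rangle$ on $A\times\Omega$ vanish in $\bbC[[t]].$

By Remark~\ref{rem1} there are $v_1,\dots,v_r\in V$ and $v'_1,\dots,v'_r\in V'$ for
which $m(\phi)=\det\langle E_\phi v_i,v'_j\rangle$ does not vanish at $\phi_0.$ For
every $\phi$ near $\phi_0$ define
\begin{equation}
\tilde\gamma(\phi)=\big(\{f\in V:\langle E_\phi f,v'_j\rangle=0\ \forall j\},\
\{h\in V':\langle E_\phi v_i,h\rangle=0\ \forall i\}\big).
\end{equation}
This is a holomorphic map to $\Gr_r,$ and $\tilde\gamma(\phi_0)=\gamma(\phi_0)$
lies in a chart $O.$ If $f$ belongs to the first space, or $h$ to the second,
then the minor formed with $(v_1,\dots,v_r,f)$ and $(v'_1,\dots,v'_r,h)$ equals
$m(\phi)\langle E_\phi f,h\rangle.$ It follows that
$\cF(\hat\phi,\tilde\gamma(\hat\phi))=0$ as a formal series.

Let $\Upsilon(\phi)=(\pi\phi,\tilde\gamma(\phi)),$ which takes values in the finite
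dimensional manifold $\range\pi\times O.$ For $x=(x_1,x_2)$ in this manifold set
$\varphi(t,x)=\Xi(P\phi_0+tw+x_1,x_2).$ By~\eqref{reduction} and~\eqref{Vprops},
the formal series $\hat x=\Upsilon(\hat\phi)$ satisfies
$\hat\phi=\varphi(t,\hat x).$ It therefore solves
\begin{equation}
\dot x=d\Upsilon_{\varphi(t,x)}\big[\cV(\varphi(t,x),w)\big].
\label{ode}
\end{equation}
This is a holomorphic ordinary differential equation in finitely many
variables, so $\hat x$ converges. Hence $\hat\phi$ converges in $\cD$ for small
$t.$ Its sum solves~\eqref{flow} and has rank $r,$ so it is embeddable. Any
solution of~\eqref{flow} of rank $r,$ defined on a real interval with endpoint
$0,$ likewise gives a solution of~\eqref{ode}. It therefore agrees with this one
near $0.$

\emph{Step 2: continuation.} It suffices to continue the solution analytically
along each ray in the disc. Rotating $w,$ we consider the positive axis. Let
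$[0,t_*),$ with $t_*\leq2,$ be the maximal interval on which there is a real
analytic solution in $\cE_\epsilon$ of rank $r.$ By~\eqref{Vprops},
$\phi(t)$ is Lipschitz in $H^3,$ with constant $C\|w\|_3.$ Together
with~\eqref{apriori} this gives~\eqref{flowprops}, and so
$\phi(t)\in\cE_{\epsilon/2}$ if $\delta$ is small. By Corollary~\ref{cor2},
$\phi(t)$ converges in $\cD,$ as $t\to t_*,$ to some $\phi_*\in\cE_\epsilon.$

We must show that the rank does not drop at $\phi_*.$ Let $e(t):V\to V'^*$ be
defined by the form $\langle E_{\phi(t)}f,h\rangle.$ By~\eqref{lax} the derivative
of this form is
$\langle E_\phi f,\Pi^t\mathsf a^th\rangle-\langle E_\phi\mathsf bf,h\rangle.$
Replace $\mathsf bf$ and $\Pi^t\mathsf a^th$ by the elements of $V$ and $V'$ of
least norm that are congruent to them modulo the null-spaces. We obtain
$\dot e=\alpha e-e\beta,$ where the matrices $\alpha(t),\beta(t)$ are continuous,
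because the rank is constant. By Proposition~\ref{prop4}(a) they are bounded on
$[0,t_*).$ Hence
\begin{equation}
e(t)=M_1(t)\,e(0)\,M_2(t),\qquad \dot M_1=\alpha M_1,\quad\dot M_2=-M_2\beta,
\label{transport}
\end{equation}
where $M_i(0)=\Id,$ and the $M_i(t)$ have invertible limits at $t_*.$ Thus
$r(\phi_*)=r.$ Step~1, applied at $\phi_*,$ continues the solution past $t_*.$
Therefore $t_*=2.$
\end{proof}

We set $\Exp(\phi_0,w)=\phi(1).$ If $(\phi_0,w)$ varies in a compact set, then
Corollary~\ref{cor2} shows that the $\phi(t),$ for $|t|\leq3/2,$ lie in a compact
subset of $\cD.$ By Cauchy's estimates, $\Exp=\sum c_k$ converges uniformly on
compact sets. In particular $\Exp$ is continuous, and holomorphic in $w.$ As
$\phi(1-t)$ solves~\eqref{flow} with $-w$ in place of $w,$ every $\phi\in\cE$ of
small $H^4$-norm can be written as
\begin{equation}
\phi=\Exp(\kappa,P\phi),\quad\text{where }\kappa=\Exp(\phi,-P\phi)\in\cE\cap\cN,
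\quad\|\kappa\|_4\leq C\|\phi\|_4.
\label{gauge}
\end{equation}

\begin{remark}
In~\cite{Ep3} Epstein proposed wiggling embeddable structures in order to obtain
a priori bounds on their derivatives. For $H^4$-small deformations, \eqref{gauge}
and Corollary~\ref{cor2} give such bounds for derivatives of all orders.
\end{remark}

\section{The Kuranishi space}

Let $\cK=\cE_\epsilon\cap\cN.$ By a \emph{functional} we mean the pairing of
elements of $\cD$ with a smooth section of the dual bundle. The second half of
the next proof is a special case of Mazet's proper image theorem~\cite{Ma}. The
facts we use about analytic sets and coherent sheaves can be found
in~\cite{GrR,GuR}.

\begin{proposition}\label{prop7}
There are functionals $\ell=(\ell_1,\dots,\ell_d)$ that map a neighborhood of $0$
in $\cK$ homeomorphically onto an analytic subset $K$ of a polydisc
$\Delta\subset\bbC^d.$ If $\sigma:K\to\cD$ is the inverse, then
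$\lambda\circ\sigma$ is holomorphic on $K$ for every functional $\lambda.$
\end{proposition}
\begin{proof}
Let $\cZ_r$ be the set of $(\phi,\gamma),$ with $\phi\in H^4,$
$\|\phi\|_4<\epsilon$ and $\gamma$ in the union of the charts covering $\cC_r,$
such that
\begin{equation}
P\phi=0,\qquad\cF(\phi,\gamma)=0,\qquad\rank E_\phi\leq r.
\end{equation}
Over a chart, \eqref{reduction} shows that $\cZ_r$ lies in the finite dimensional
complex submanifold $\{(\Xi(x,\gamma),\gamma):x\in\range\pi\},$ where it is cut
out by holomorphic equations. So $\cZ_r$ is a finite dimensional, reduced complex
space. The projection $(\phi,\gamma)\mapsto\phi$ is a holomorphic map to $\cD,$
with values in $\cK.$ The subset where the rank equals $r$ is the complement of
an analytic set, so its closure, $\widetilde K_r,$ is analytic. On this subset
$\gamma=\gamma(\phi),$ and therefore $\widetilde K_r$ is a closed subset of
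$\cK\times\cC_r.$ We obtain a proper, surjective, holomorphic map
\begin{equation}
p:\widetilde K=\widetilde K_0\amalg\cdots\amalg\widetilde K_M\longrightarrow\cK.
\end{equation}

By Corollary~\ref{cor2}, $\cK_1=\{\phi\in\cK:\|\phi\|_4\leq\epsilon/4\}$ is compact
in $\cD.$ The set $\{p(x)=p(x')\}\subset\widetilde K\times\widetilde K$ is the
intersection of the analytic sets $\{\lambda p(x)=\lambda p(x')\}.$ On the compact
set $p^{-1}(\cK_1)\times p^{-1}(\cK_1),$ finitely many of these suffice. This gives
an $\ell$ that is injective on $\cK_1.$ If $\Delta$ is small, then
$\cK_1\cap\ell^{-1}(\Delta)$ is open in $\cK,$ and $q=\ell\circ p$ is a proper map
from its preimage to $\Delta.$ By the theorems of Remmert and Grauert, the image
$K$ is analytic and $q_*\cO$ is coherent.

The germs of all the functions $\lambda\circ p$ generate a finitely generated
submodule of $(q_*\cO)_0.$ We adjoin to $\ell$ finitely many functionals giving
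generators, and redefine $\Delta,q,K$ accordingly. Now every $\lambda\circ p$
defines a section of the coherent sheaf
$\operatorname{coker}(\cO_\Delta\to q_*\cO),$ whose germ at $0$ vanishes. The
subsheaf generated by any family of sections of a coherent sheaf is coherent.
These sections therefore all vanish on one smaller polydisc, which we again call
$\Delta.$
\end{proof}

To pass from $K$ to the ambient space we use a standard extension operator,
compare~\cite{Bun}.

\begin{lemma}\label{lem3}
Let $\Delta'\Subset\Delta$ be a polydisc. There are measures $\mu_j,$ supported
in a fixed compact subset of $K,$ and holomorphic functions $\chi_j$ on
$\Delta',$ with $\sum\|\mu_j\|\sup|\chi_j|<\infty,$ such that
\begin{equation}
\Ext g=\sum_j\chi_j\int g\,d\mu_j
\end{equation}
agrees with $g$ on $K\cap\Delta',$ for every $g\in\cO(K).$
\end{lemma}
\begin{proof}
Choose a polydisc $\Delta''$ with $\Delta'\Subset\Delta''\Subset\Delta.$ As $\cO(K)$
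is a nuclear Fr\'echet space, restriction to the Banach space of bounded
holomorphic functions on $K\cap\Delta''$ is a nuclear map. By the Hahn--Banach
theorem it has the form $g\mapsto\sum g_j\int g\,d\mu_j,$ with $|g_j|\leq1$ and
$\sum\|\mu_j\|<\infty,$ the measures being supported in one compact set. By
Cartan's Theorem~B and the open mapping theorem, the $g_j$ extend to functions
$\chi_j$ on $\Delta''$ that are uniformly bounded on $\Delta'.$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Discarding redundant functionals, we can assume that $\ell:\cN\to\bbC^d$ is onto.
Let $\cN'$ be its null-space, and use $\ell$ to identify a complement of $\cN'$ in
$\cN$ with $\bbC^d.$ This gives the splitting of $\cD.$

The operator $\Ext$ can be applied to continuous maps $K\to\cD,$ and it produces
holomorphic maps. Testing with functionals shows that $\Ext\sigma$ extends
$\sigma.$ After shrinking $\Delta,$ we can thus assume that $\sigma$ is the
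restriction of a holomorphic map $\Delta\to\cN,$ and that
$\sigma(K)\subset\cE_\delta.$ Then $\Exp(\sigma(z),w)=\sum c_k(\sigma(z),w)$ is a
locally uniform limit of holomorphic functions of $z\in K,$ so its composition
with any functional is holomorphic on $K.$ Applying $\Ext$ in the variable $z,$
we define
\begin{equation}
\eta(z,w)=\Ext\big[\Exp(\sigma(z),w)-z-w\big],\qquad
\Psi(z,w,n)=z+w+n+\eta(z,w).
\end{equation}
The map $\eta$ is holomorphic for $z\in\Delta'$ and $\|w\|_4<\delta.$
By~\eqref{flowprops} it takes values in $\cN$ and is bounded in $H^4.$ Since
$\ell\sigma(z)=z$ on $K,$ we have $\ell\eta(z,0)=0$ on all of $\Delta'.$ The Schwarz
lemma and Cauchy's estimates show that $\ell\eta$ and its $z$-derivatives are
$O(\|w\|_4)$ on a smaller polydisc.

For small $\|w\|_4$ and $z',$ the equation $z+\ell\eta(z,w)=z'$ is therefore
solved uniquely, and holomorphically in $(z',w),$ by the contraction principle.
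The map $\Psi$ fixes $w$ and acts on $n$ by a translation. Hence it is a
biholomorphic map from a neighborhood of $0$ onto
$\{\phi\in\cD:\|\phi\|_4<\delta'\},$ for small $\delta'.$

For $z\in K$ we have $\Psi(z,w,0)=\Exp(\sigma(z),w)\in\cE.$ Conversely,
\eqref{gauge} shows that every element of $\cE_{\delta'}$ has this form, with
$z=\ell\kappa$ and $w=P\phi.$ This proves the first statement. The curve
$\Psi(z,tw,0)$ solves~\eqref{flow}, so it is a wiggle, and the relative index is
constant along it by~\eqref{flowprops}. The statements about the fillings are
proved in Proposition~\ref{prop8} below.
\end{proof}

Corollary~\ref{cor1} follows from the corresponding classical properties of the
analytic set $K,$ as the sets $\{z\in K:r(\sigma(z))\leq k\}$ are analytic.

\section{Stable embeddings}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The stable functions clearly form a subalgebra, $A_s.$ For a sequence
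$\phi_n\to0$ in $\cE$ that satisfies the conclusions of
Proposition~\ref{prop3}, we call the space $A'$ in~\eqref{limitspace} a
\emph{limit space}. If $f$ is stable, with approximants $f_n,$ then
$\cS f_n\in\ker E_{\phi_n}$ tends to $f,$ so $f$ lies in every limit space.
Conversely, if $f$ lies in every limit space, then its $\Gamma^3$-distance to
$\ker E_{\phi_n}$ tends to $0$ for every sequence $\phi_n\to0$ in $\cE.$ By
Proposition~\ref{prop4}(a),
\begin{equation}
f-v_n\in\ker E_{\phi_n},\quad\text{for some }v_n\to0\text{ in }V.
\label{stable}
\end{equation}
Then $L_{\phi_n}(f-v_n)\to f$ in $\CI(Y),$ so $f$ is stable. Thus $A_s$ is the
intersection of all limit spaces.

Next we show that $A_s$ has finite codimension. For $f\in A,$ the restriction of
$\langle E_{\sigma(z)}f,\cdot\rangle$ to $V'$ defines an element of the Noetherian
module $\cO_{K,0}\otimes V'^*.$ Choose $f_1,\dots,f_k$ that give generators of the
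submodule spanned by these elements. By Proposition~\ref{prop4}(a), for each
$f\in A$ there are germs $b_j\in\cO_{K,0}$ with
\begin{equation}
f(z)=f-\sum_jb_j(z)f_j\in\ker E_{\sigma(z)}.
\end{equation}
We claim that $f(0)$ is stable; this bounds the codimension of $A_s$ by $k.$
Enlarge $V$ so that it contains $f$ and the $f_j.$ If $\phi_n\to0$ in $\cE,$ then
$\phi_n=\Exp(\sigma(z_n),w_n),$ with $z_n\to0$ and $w_n\to0$ in $\cD.$ The
corresponding solutions of~\eqref{flow}, for $0\leq t\leq1,$ lie in a compact
subset of $\cD.$ Along them $u,$ and hence the matrix $\beta$
in~\eqref{transport}, tends uniformly to $0.$ So $M_2(1)^{-1}f(z_n)$ belongs to
$V\cap\ker E_{\phi_n}$ and tends to $f(0).$ Applying $L_{\phi_n}$ proves the claim.

It follows that $A_s$ is the intersection of finitely many limit spaces. Each of
these contains a base point free ideal, and the product of these ideals is a
base point free ideal $J\subset A_s.$ Choose finitely many $a_i\in J$ without
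common zero on $Y,$ and $F_j\in A$ whose extensions embed $\hX_0.$ Then
\begin{equation}
F=(a_i,\,a_iF_j)_{i,j}
\label{stableemb}
\end{equation}
is a stable embedding.
\end{proof}

\begin{corollary}\label{cor3}
If $Y$ is a compact, strictly pseudoconvex hypersurface in $\bbC^2,$ then near
$0$ the set $\cE$ is a complex Fr\'echet submanifold of $\cD,$ with tangent space
$\cW$ at $0.$
\end{corollary}
\begin{proof}
As $\cV(0,w)=w,$ it suffices to show that $0$ is isolated in $K.$ Otherwise there
are non-zero $z_n\to0$ in $K$ such that $\sigma(z_n)/|z_n|$ converges to some
$\psi\in\cN,$ with $\ell\psi\neq0.$ By Lempert's theorem~\cite[Theorem 1.1]{Le1},
the coordinate functions $\zeta_1,\zeta_2$ are stable. Dividing the equations
$E_{\sigma(z_n)}(\zeta_j-v_{jn})=0$ from~\eqref{stable} by $|z_n|$ gives, in the
limit, $\Pi(\psi\pa\zeta_j)=0.$ Hence $\psi\pa\zeta_j=-\dbar g_j,$ with $g_j$
smooth. Choose a complex vector field $\xi$ on $Y$ with $\xi\zeta_j=g_j.$ Then
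$[\xi,\bZ]\equiv\psi Z$ modulo $\bZ.$ For $u=\theta(\xi),$ both $\xi-\xi_u$ and
$[\xi-\xi_u,\bZ]$ are horizontal, which forces $\xi-\xi_u$ to be a multiple of
$\bZ.$ Thus $\psi=D_0u\in\cW\cap\cN=\{0\},$ a contradiction.
\end{proof}

\begin{remark}
If $K$ is a point, then $r(\phi)=0$ for all small $\phi\in\cE,$ and every
embedding is stable. Hence $K$ has positive dimension in the examples
of~\cite{CL}.
\end{remark}

\section{Stein fillings in families}

The holomorphic extension of a CR-map $F$ to the normal Stein filling is denoted
by $\hF.$ We call an embedding $F$ \emph{simple} if there is a collar of $Y$ on
which $\hF$ is an immersion, and whose points are the only preimages of their
images. The stable embedding~\eqref{stableemb} is simple. We need a version,
with parameters, of the construction of Harvey and Lawson~\cite{HL}.

\begin{lemma}\label{lem4}
Let $\phi_b\in\cE$ and $F_b\in\CI(Y;\bbC^N)$ depend holomorphically on a point $b$
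of a complex manifold $\mathcal B.$ Suppose that $\dbar_{\phi_b}F_b=0,$ and that
$F_{b_0}$ is a simple embedding. After shrinking $\mathcal B$ about $b_0,$
\begin{equation}
\cX=\{(x,b):x\in\hF_b(\hX_{\phi_b})\}\subset\bbC^N\times\mathcal B
\end{equation}
is a pure dimensional analytic variety, with smooth boundary
$Y\times\mathcal B.$ The projection to $\mathcal B$ is proper, and is a submersion
near the boundary. The map $\hF_b$ is the normalization of the fiber over $b.$
\end{lemma}
\begin{proof}
If $x_1\notin F_{b_1}(Y),$ then, as $\dim Y=3,$ a generic linear map
$\varpi:\bbC^N\to\bbC^2$ satisfies $\varpi x_1\notin\varpi F_{b_1}(Y).$ For
$(\zeta,b)$ near $(\varpi x_1,b_1),$ the fiber $(\varpi\hF_b)^{-1}(\zeta)$ is a
compact analytic subset of a Stein space, so it is finite. Put $v=\varpi F_b$ and
$\tau=\overline{\varpi F_{b_1}-\varpi x_1}.$ If $\dbar_{\phi_b}g=0,$ then the
Cauchy--Fantappi\`e formula gives, with multiplicities and a universal constant
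$c,$
\begin{equation}
\sum_{\varpi\hF_b(x)=\zeta}\hat g(x)=
c\int_Yg\,\frac{(\tau_1d\tau_2-\tau_2d\tau_1)\wedge dv_1\wedge dv_2}
{(\tau\cdot(v-\zeta))^2}.
\label{trace}
\end{equation}
The right hand side is holomorphic in $(\zeta,b)$ when $g$ depends holomorphically
on $b.$ Taking for $g$ the polynomials in $F_b,$ we see that the symmetric
functions of the points $\hF_b(x)$ in this sum are holomorphic. Thus, away from
\begin{equation}
\mathcal Y=\{(F_b(y),b):y\in Y,\ b\in\mathcal B\},
\end{equation}
the set $\cX$ is closed, and is locally an analytic branched cover of
$\bbC^2\times\mathcal B.$ By the maximum principle it is proper over $\mathcal B.$
Suppose that $x_1$ has only one preimage, a smooth point at which $\hF_{b_1}$ is
an immersion. For generic $\varpi$ it has multiplicity one, and so, near
$(x_1,b_1),$ the set $\cX$ is the graph of a holomorphic function of $(\zeta,b).$

Near $b_0,$ suitable linear projections map $\mathcal Y$ locally onto real
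hypersurfaces in $\bbC^2\times\mathcal B,$ whose slices are strictly pseudoconvex.
Their CR-structure is spanned by $\bZ+\phi_bZ$ and the $\pa/\pa\bar b_i,$ so the
components of $F_b$ are CR-functions on them. By Lewy's extension theorem,
$\mathcal Y$ is the boundary of a complex manifold $\cX_1,$ which we take to be a
thin collar. By uniqueness of CR-extensions and the identity theorem,
$\cX_1\subset\cX.$

As $F_{b_0}$ is simple, the first part of the proof shows that, for $b$ near $b_0,$
the collar $\cX_1$ is the only sheet of $\cX$ along its inner end. Cut the fiber
of $\cX$ there, and replace its outer part by the fiber of $\cX_1.$ The result is
a compact variety in $\bbC^N$ with smooth boundary $F_b(Y).$ Its normalization is
a normal Stein filling, and hence equals $\hX_{\phi_b}.$ This variety is
therefore the whole fiber, and the lemma follows.
\end{proof}

The next result completes the proof of Theorem~\ref{thm1}.

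\begin{proposition}\label{prop8}
Along the solutions in Proposition~\ref{prop6}, the singularities of
$\hX_{\phi(t)}$ and the diffeomorphism type of $X_{\phi(t)}$ are constant.
\end{proposition}
\begin{proof}
The statement is local in $t.$ As the rank of $E_{\phi(t)}$ is constant, a simple
embedding of $\phi(t_0)$ extends to a holomorphic family of CR-embeddings $F_t.$
Let $\cX$ be given by Lemma~\ref{lem4}. Differentiating $\dbar_{\phi(t)}F_t=0,$ and
using~\eqref{lax0}, shows that $g_t=\dot F_t-\xi_{u(t)}F_t$ is a CR-map for
$\phi(t).$

Let $\Sigma$ be the analytic set where $\cX$ is singular or its projection is not
a submersion. It avoids a neighborhood of the boundary, so it meets each fiber
in a finite set. Formula~\eqref{trace}, applied to polynomials in $(F_t,g_t),$
shows that $\hat g_t\circ\hF_t^{-1}$ is holomorphic on $\cX\setminus\Sigma.$
Consider the vector field
\begin{equation}
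\nu=\pa_t+(\hat g_t\circ\hF_t^{-1})\cdot\pa_x.
\end{equation}
Along the boundary, $\pa_t+\dot F_t\cdot\pa_x$ and $(\xi_uF_t)\cdot\pa_x$ are both
tangent to $\cX,$ and hence so is $\nu.$ The normal component of $\nu$ is
holomorphic on the connected fibers of $\cX\setminus\Sigma,$ so it vanishes
identically.

As $\Sigma$ has codimension at least two, $\nu$ extends to a holomorphic vector
field on the normalization of $\cX.$ Since $\nu t=1,$ its flow exhibits the
normalization as a product over the $t$-disc, near each interior point. The
fibers are therefore normal, so they are the spaces $\hX_{\phi(t)},$ and their
singularities are independent of $t.$ Their minimal resolutions form a smooth
proper family of manifolds with boundary, to which Ehresmann's theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
It suffices to prove the local statement. By Theorem~\ref{thm1}, this follows
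from the case $\mathcal B=K$ of the following claim: if $\phi_b\in\cE$ is a
holomorphic family over a reduced complex space $\mathcal B,$ then each
$b_0\in\mathcal B$ has a neighborhood over which $X_{\phi_b}$ has finitely many
diffeomorphism types. We use induction on $\dim\mathcal B,$ the case of dimension
zero being trivial.

Take $\phi_{b_0}$ as the reference structure. Let $F$ be the simple, stable
embedding~\eqref{stableemb}, and enlarge $V$ so that it contains the components
of $F.$ By Remark~\ref{rem1}, $V\cap\ker E_{\phi_b}$ is the null-space of a
holomorphic matrix. On each irreducible component of $\mathcal B$ it defines a
meromorphic map to a Grassmannian. By Hironaka's theorem, after a proper
modification, $\mathcal B$ is smooth and this map is holomorphic. Its value at
each $b$ is contained in $\ker E_{\phi_b}.$ By compactness it suffices to work
near one point over $b_0.$ There its value contains the components of $F,$
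by~\eqref{stable}. Extending them to local holomorphic sections, and applying
$L_{\phi_b},$ we obtain a family $F_b$ as in Lemma~\ref{lem4}. We can assume that
$\mathcal B$ is connected.

Let $\cX'\to\cX$ be a resolution that is an isomorphism over the regular part,
and whose exceptional divisor has simple normal crossings. By the theorems of
Remmert and Sard, there is a proper analytic subset
$\mathcal B_1\subset\mathcal B,$ outside of which $\cX'$ and all strata of this
divisor are submersive over $\mathcal B.$ For $b\notin\mathcal B_1$ the fiber of
$\cX'$ is a resolution of $\hX_{\phi_b}.$ Its compact curves are contracted by the
map to $\bbC^N,$ so they lie in the exceptional divisor. Locally in $b$ they thus
form finitely many smooth families, with constant intersection numbers and
canonical degrees. The $(-1)$-curves can therefore be blown down
simultaneously, see~\cite{FN}, and this can be repeated until all the fibers are
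minimal. By Ehresmann's theorem the diffeomorphism type of $X_{\phi_b}$ is
constant on the connected set $\mathcal B\setminus\mathcal B_1.$ The induction
hypothesis applies to $\mathcal B_1,$ which completes the proof.
\end{proof}

\end{document}
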